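\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\labelenumi}{\alph{enumi})}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\an}{{\rm an}}
\newcommand{\bir}{{\rm bir}}
\newcommand{\et}{{\rm et}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\proof}{\noindent{\it Proof. }}
\newcommand{\proofend}{\hfill $Q.E.D.$\medskip}
\newcommand{\rem}{\noindent{\it Remark. }}

\begin{document}
\title{Finiteness of Kato homology over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof that higher Chow groups, Frobenius homology and Kato
homology of zero-cycles over a finite field are finite with finite
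coefficients. The proof is the same for all primes, and uses neither Gabber's
alterations nor resolution of singularities.
\end{abstract}

\section{Introduction}
The motivic form of Bass' conjecture predicts finite generation of the higher
Chow groups of a scheme $X$ of finite type over a finite field $k$ of
characteristic $p$. Geisser \cite{fg} studies these groups together with
Frobenius homology and Kato homology. For zero-cycles, where
$H^c_i(X,A)=CH_0(X,i,A)$, the three theories form an exact sequence
\begin{equation}\label{les}
\cdots\to H^c_{i-1}(X,A)\stackrel{\alpha}{\to} H^F_i(X,A)
\stackrel{\beta}{\to} H^K_i(X,A)\to H^c_{i-2}(X,A)\to\cdots .
\end{equation}
His finiteness theorem \cite[Thm.~2.13]{fg} says that all terms are finite for
$A=\Z/m$, if $p\nmid m$ or if resolution of singularities holds. We prove it
without either hypothesis.

\begin{theorem}\label{main}
Let $X$ be separated and of finite type over $k$, and let $m\geq1$.
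\begin{enumerate}
\item The groups $H^c_i(X,\Z/m)$, $H^F_i(X,\Z/m)$ and $H^K_i(X,\Z/m)$ are
finite.
\item If $X$ is smooth, proper and connected, then $H^K_0(X,\Z/m)\cong\Z/m$,
and $H^K_i(X,\Z/m)=0$ for $i>0$.
\end{enumerate}
\end{theorem}

The integral statement \cite[Thm.~3.10]{fg} follows, see Corollary
\ref{integral}.

Part b) is Kato's conjecture \cite{kato}, and the known cases of a) were
deduced from it. Jannsen \cite{jannsen} and Jannsen-Saito \cite{js} proved it
under resolution of singularities, and Kerz-Saito \cite{ks} for $p\nmid m$.
The proof of Kerz and Saito is an induction on the conjecture which uses
configuration complexes of log pairs, Gabber's alterations of degree prime to
$l$, and a construction of pull-back maps on Kato homology. Kato homology was
then identified with weight homology, away from $p$ or under resolution of
singularities \cite{ks2,kelly}. We do not know of an earlier proof of the
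$p$-part in all degrees without resolution.

None of these tools appears below. We compare etale cohomology directly to the
cohomology of the Berkovich space $X^\an$. On the complement of a normal
crossing divisor, the difference between the two can be pushed into a
hyperplane section. To reach this case we take an alteration $X'\to X$ of
de Jong with group $G$, and a curve $P$ on which $G$ acts freely. Then
$Y=(X'\times P)/G$ is smooth, and since $P$ is geometrically connected,
$Y^\an\to X^\an$ has a section up to homotopy. This section takes the place of
the pull-back maps, and it makes the degree of the alteration irrelevant. Two
hyperplane sections of $Y$ finish the proof.

Several steps are adapted from earlier work. Lemma \ref{contract} is due to
Berkovich and Thuillier \cite{ber1,thuillier}, Lemma \ref{curve} is Serre's
construction \cite{serre}, Lemma \ref{rational} is essentially in \cite{ber3}
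for $l\neq p$, and Lemma \ref{lefschetz} is a form of the Lefschetz condition
of \cite{js,ks}. We include their proofs. The link between Berkovich spaces and
weight homology was observed by Thuillier, see the introduction of \cite{ks2},
and is studied in \cite{mv}. The new steps are Propositions \ref{section} and
\ref{key}. The results we quote are stated where they are needed, and none of
them concerns Kato homology.

\section{Analytic spaces}
All schemes are separated and of finite type over $k$, and
$\bar X=X\times_k\bar k$. We denote by $X^\an$ the topological space of pairs
consisting of a point of $X$ and an absolute value on its residue field. For
$X=\Spec R$ this is the space of multiplicative seminorms on $R$, with the
topology of pointwise convergence. The space $X^\an$ is locally compact and
Hausdorff. Open and closed embeddings and proper maps induce maps of the same
kind, finite universal homeomorphisms induce homeomorphisms, and
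$(X/G)^\an=X^\an/G$ for a finite group $G$ acting on a quasi-projective $X$;
see \cite[Ch.~3]{ber1}. For integral $X$, let $X^\bir\subseteq X^\an$ be the
subspace of absolute values on $k(X)$.

If $V=\Spec R$, let $V^\circ\subseteq V^\an$ be the compact set of seminorms
bounded by $1$. If $X$ is proper, then the $V^\circ$ cover $X^\an$ when the $V$
cover $X$. In this case an ideal sheaf $I$ defines a continuous function
$|I|:X^\an\to[0,1]$, given on $V^\circ$ by $\max_{a\in I(V)}|a|_x$. It is
compatible with pull-back, and vanishes exactly on the analytic space of the
subscheme defined by $I$.

\begin{lemma}\label{contract}
Let $X$ be smooth, proper and connected. There is a continuous map
$h:X^\an\times[0,1]\to X^\an$, commuting with the automorphisms of $X$, such
that
\begin{enumerate}
\item $h(x,0)=x$, and $h(x,1)$ is the trivial absolute value on $k(X)$;
\item $h(x,r)\in X^\bir$ for $r>0$;
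\item $|I|(h(x,r))=|I|(x)$ for every ideal sheaf $I$ and $r\leq |I|(x)$.
\end{enumerate}
\end{lemma}

\proof
Let $V=\Spec R\subseteq X$ be an open subset with etale coordinates, and let
$a\mapsto\sum_\nu(\partial_\nu a)T^\nu$ be the Taylor homomorphism
$R\to R[[T]]$. For $x\in V^\circ$ put
$$|a|_{h(x,r)}=\sup_\nu\, r^{|\nu|}\,|\partial_\nu a|_x .$$
For $r=0$ this is $|a|_x$, and for $0<r<1$ it is multiplicative by Gauss'
lemma. If $a\neq0$, then its Taylor series is non-zero at every closed point,
so for some $N$ the $\partial_\nu a$ with $|\nu|\leq N$ generate the unit
ideal. The supremum is therefore a maximum over $|\nu|\leq N$, and is at least
$r^N$. This gives continuity, a) and b). Part c) follows from
$|a|_x\leq|a|_{h(x,r)}\leq\max(|a|_x,r)$.

The $\partial_\nu$ with $|\nu|\leq n$ are a basis of the differential operators
of order at most $n$. Hence $|a|_{h(x,r)}$ is the supremum of
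$r^n|\delta a|_x$ over all $n$ and all such operators $\delta$, and does not
depend on the coordinates. The formula is also compatible with inverting an
element $b\in R$ with $|b|_x=1$. So the local maps glue along a finite closed
cover by sets $V^\circ$, and commute with automorphisms.
\proofend

\begin{definition}
A quotient variety is the quotient of a smooth, projective and connected scheme
by a finite group.
\end{definition}

The map $h$ descends to every quotient variety $X$ and still satisfies a), b)
and c). In particular, $X^\an$ is contractible.

We use two results on the existence of smooth schemes. The first is de Jong's
theorem \cite[Thm.~7.3]{dj1}, \cite[Thm.~5.13]{dj2}. Let $X$ be integral and
projective, and $Z$ the support of an effective Cartier divisor. Then there is
a smooth, projective and connected $X'$ with an action of a finite group $G$,
and a $G$-invariant alteration $X'\to X$, such that $k(X')^G/k(X)$ is purely
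inseparable and the preimage of $Z$ is a union of smooth $G$-stable divisors
which meet transversally. Note that $X'/G\to X$ is a finite universal
homeomorphism over a dense open subset.

The second is Poonen's Bertini theorem \cite[Thm.~1.3]{poonen}: given finitely
many disjoint smooth subschemes of a projective space over $k$, there is a
hypersurface transversal to all of them.

\begin{lemma}\label{curve}
Every finite group $G$ acts freely on some smooth, projective and geometrically
connected curve $P$ over $k$.
\end{lemma}

\proof
Let $G$ permute the factors of $Q=\prod_{g\in G}\mathbb P^2$. The action is
free outside a closed subset $B$ of codimension at least $2$. By Bertini's
theorem, $\dim Q-1$ successive hypersurfaces cut out a smooth curve in $Q/G$
which misses the image of $B$. Its preimage $P$ is etale over it, hence smooth.
It is geometrically connected because it is a complete intersection of ample
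divisors in $Q$.
\proofend

\begin{proposition}\label{section}
Let $X$ be a quotient variety of dimension $d$, $Z$ the support of an effective
Cartier divisor, and $U=X-Z$. There is a smooth projective $Y$ of dimension
$d+1$ and a map $f:Y\to X$ such that
\begin{enumerate}
\item $Y_U=f^{-1}(U)$ is the complement of a simple normal crossing divisor;
\item there is a proper continuous map $\sigma:U^\an\to Y_U^\an$ with $f\sigma$
properly homotopic to the identity.
\end{enumerate}
\end{proposition}

\proof
Take $X'$ and $G$ from de Jong's theorem and $P$ from Lemma \ref{curve}, and
let $Y=(X'\times P)/G$. The diagonal action is free, so $X'\times P\to Y$ is
etale. Thus $Y$ is smooth and a) holds.

Let $\Spec R\subseteq P$ be open and non-empty, and let $(b_i)$ be a $k$-basis
of $R$. An absolute value $x$ on $k(X')$ extends to $k(X')\otimes_kR$ by
$$\Big|\sum a_i\otimes b_i\Big|=\max|a_i|_x .$$
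This norm is multiplicative, because $\kappa\otimes_kR$ is a domain for the
residue field $\kappa$ of $x$. The resulting absolute value on $k(X'\times P)$
depends neither on the basis nor on $R$. We obtain a continuous $G$-equivariant
map $X'^{\,\bir}\to(X'\times P)^\an$. Since $X'^{\,\bir}/G=X^\bir$, it descends
to a continuous section $s:X^\bir\to Y^\an$ of $f$.

Let $I$ be the ideal sheaf of $Z$. By Lemma \ref{contract} c), the homotopy
$$h_t(x)=h\big(x,\,t\cdot|I|(x)\big),\qquad 0\leq t\leq1,$$
preserves the proper function $|I|:U^\an\to(0,1]$. It is therefore a proper
homotopy on $U^\an$. We have $h_0=\mathrm{id}$, and $h_1$ takes values in
$X^\bir$. Put $\sigma=sh_1$. Then $f\sigma=h_1$ is proper, hence so is
$\sigma$.
\proofend

\section{Comparison with etale cohomology}
Fix a prime $l$, which may be $p$, and let $\varphi$ be the Frobenius. We need
three standard facts.
\begin{enumerate}
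\item[(W)] If $X$ is smooth and projective and $j>0$, then $1$ is not an
eigenvalue of $\varphi$ on $H^j(\bar X_\et,\Q_l)$. This is Deligne's theorem
\cite{deligne} for $l\neq p$. For $l=p$ the eigenvalues occur in crystalline
cohomology \cite[II.5]{illusie}, and \cite{km} applies.
\item[(A)] If $U$ is smooth and affine of pure dimension $d$, then
$H^j_c(\bar U_\et,\Z/l)=0$ for $j<d$. This is the dual of the affine Lefschetz
theorem, and of \cite[Lemma 2.1]{suwa} for $l=p$; see \cite[\S1]{ks}.
\item[(B)] Let $\pi$ be the map from the analytic etale site of $X$ to the
space $X^\an$, and $\Lambda=\Z/l^n$. The stalk of $R^b\pi_*\Lambda$ at $x$ is
the Galois cohomology $H^b(\mathcal H(x),\Lambda)$ of the completed residue
field, and $H^j_c(X^\an,R\pi_*\Lambda)\cong H^j_c(X_\et,\Lambda)$ functorially
\cite[\S\S4.2, 5.2, 7.1]{ber2}. There is no restriction on $l$.
\end{enumerate}

By (B) we have a triangle
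$\Lambda\to R\pi_*\Lambda\to\tau_{\geq1}R\pi_*\Lambda$ on $X^\an$, which
commutes with restriction to open and closed subschemes.

\begin{definition}
We write $W^j(X)$, $E^j(X)$ and $C^j(X)$ for the inverse limits over $n$ of
$H^j_c(X^\an,-)$ applied to the three terms of this triangle.
\end{definition}

Thus $E^j(X)=H^j_c(X_\et,\Z_l)$, and $C^j(X)=0$ for $j\leq0$. By part a) of the
next lemma all groups in the inverse systems are finite. Hence
$W^j(X)=H^j_c(X^\an,\Z)\otimes\Z_l$, and there is an exact sequence
\begin{equation}\label{wec}
\cdots\to W^j(X)\stackrel{\iota}{\to}E^j(X)\to C^j(X)\to W^{j+1}(X)\to\cdots .
\end{equation}
It is compatible with proper pull-back and with localization sequences, and is
invariant under finite universal homeomorphisms.

\begin{lemma}\label{rational}
Let $X$ be any scheme.
\begin{enumerate}
\item The group $H^j_c(X^\an,\Z)$ is finitely generated, and zero for
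$j>\dim X$.
\item The map $W^j(X)_\Q\to H^j_c(\bar X_\et,\Q_l)$ is an isomorphism onto the
generalized eigenspace of $\varphi$ for the eigenvalue $1$. In particular,
$\iota$ is rationally injective.
\item If $X$ is smooth and affine of pure dimension $d$, then $E^j(X)=0$ for
$j<d$, the group $E^d(X)$ is torsion free, and $C^d(X)=E^d(X)/\iota W^d(X)$ is
torsion.
\end{enumerate}
\end{lemma}

\proof
By de Jong's theorem, localization and induction on the dimension, it suffices
to prove a) and b) for a quotient variety $X=X'/G$. Then $X^\an$ is
contractible, which gives a). In b), both sides are $\Q_l$ for $j=0$. For $j>0$
both vanish, by (W) and $H^j(\bar X,\Q_l)=H^j(\bar X',\Q_l)^G$.

In c), it follows from (A) that $H^j_c(\bar X,\Z_l)$ is zero for $j<d$ and
torsion free for $j=d$. Hence $E^j(X)=0$ for $j<d$ and
$E^d(X)=H^d_c(\bar X,\Z_l)^\varphi$. The last claim now follows from a) and b).
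\proofend

\begin{lemma}\label{lefschetz}
Let $Y$ be smooth and projective of pure dimension $e$, $D$ a simple normal
crossing divisor, and $H$ a smooth ample divisor transversal to the strata of
$D$. Then $C^j(Y-H-D)=0$ for $j\leq e$. Consequently
$C^j(Y-D)\to C^j(H-D)$ is injective for $j\leq e$.
\end{lemma}

\proof
We use induction on $e$, the case $e=0$ being trivial. If $D_1$ is a component
of $D$ and $D'$ is the union of the others, then we have the exact sequence
$$C^{j-1}(D_1-H-D')\to C^j(Y-H-D)\to C^j(Y-H-D'),$$
and the left group vanishes for $j\leq e$ by induction. So we can assume that
$D$ is empty and $Y$ is connected. Then $U=Y-H$ is affine, and $C^e(U)$ is
torsion by Lemma \ref{rational} c).

If $e=1$, then $C^1(U)$ injects into $C^1(Y)$, since $C^0(H)=0$. As $Y^\an$ is
contractible, $C^1(Y)=H^1(Y_\et,\Z_l)$, which is torsion free. Hence
$C^1(U)=0$.

If $e>1$, then $H$ is connected, so $Y^\an$ and $H^\an$ are both contractible.
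Thus $W^*(U)=0$ and $C^j(U)=E^j(U)$. This group is zero for $j<e$ and torsion
free for $j=e$, so it vanishes in both cases.
\proofend

\begin{proposition}\label{key}
Let $X$ be a quotient variety of dimension $d$, and $U\subseteq X$ a smooth open
subset which is the complement of an ample Cartier divisor. There is a closed
subset $T\subsetneq U$ such that $C^j(U-T)\to C^j(U)$ is zero for $j\leq d$.
\end{proposition}

\proof
We can assume $d>0$. Take $f:Y_U\to U$ and $\sigma$ from Proposition
\ref{section}, so that $\sigma^*f^*$ is the identity of $W^*(U)$. We first show
that
$$f^*:C^j(U)\to C^j(Y_U)$$
is injective for $j\leq d$.

For $j<d$ we have $E^j(U)=0$, so $C^j(U)$ embeds into $W^{j+1}(U)$, and $f^*$
is injective on this group. For $j=d$, let $u\in E^d(U)$ with $f^*u=\iota w$
for some $w\in W^d(Y_U)$. We have to show that $u\in\iota W^d(U)$. Rationally,
$u=\iota v$ for some $v\in W^d(U)_\Q$ by Lemma \ref{rational} c). Then
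$f^*v=w$ rationally by Lemma \ref{rational} b), hence $v=\sigma^*w$. So
$u-\iota\sigma^*w$ is a torsion element of $E^d(U)$, and is therefore zero.

Now cut $Y$ twice by hypersurfaces transversal to the strata of the boundary.
We obtain a smooth closed subscheme $S\subseteq Y_U$ of dimension at most
$d-1$, and $C^j(Y_U)\to C^j(S)$ is injective for $j\leq d$ by Lemma
\ref{lefschetz}. The set $T=f(S)$ is closed in $U$ and has dimension less than
$d$. The injection $C^j(U)\to C^j(S)$ factors through $C^j(T)$, so
$C^j(U)\to C^j(T)$ is injective. The localization sequence gives the result.
\proofend

\section{Borel-Moore homology}
Let $\Z^c(X)$ be Bloch's complex of zero-cycles, and $A$ an abelian group.
Following \cite{fg}, the groups $H^c_i(X,A)$, $H^F_i(X,A)$ and $H^K_i(X,A)$ are
the homology of the complexes
$$\Z^c(X),\qquad
\mathrm{cone}\big(\varphi-1:\Z^c(\bar X)\to\Z^c(\bar X)\big),\qquad
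\Z^c(\bar X)_\varphi$$
tensored with $A$. The Frobenius permutes the generators of $\Z^c(\bar X)$ with
finite orbits. So the kernel of $\varphi-1$ is $\Z^c(X)$, and its cokernel is a
complex of free abelian groups. This gives the sequence \eqref{les}, as well as
coefficient sequences. The first two theories have localization sequences by
\cite{bloch}, hence so does the third.

For a point $x\in X_{(s)}$ of dimension $s$ and a homology theory $H$ with
localization sequences, let $H_i(x)$ be the colimit over the dense open subsets
of the closure of $x$. Recall the niveau spectral sequence
\begin{equation}\label{niveau}
E^1_{s,t}=\bigoplus_{x\in X_{(s)}}H_{s+t}(x)\Rightarrow H_{s+t}(X).
\end{equation}

\subsection{Finite coefficients}
The passage from cycles to etale cohomology is given by two known theorems,
valid for every $m$.
\begin{enumerate}
\item[(D)] By etale descent and duality for $\Z^c$ \cite[\S\S3--5]{duality},
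there are isomorphisms of finite groups
$$H^F_i(X,\Z/m)\cong H^{1-i}(X_\et,\Z^c/m)\cong
\Hom(H^i_c(X_\et,\Z/m),\Q/\Z),$$
compatible with localization and with change of $m$.
\item[(N)] For $x\in X_{(s)}$, the map $\alpha$ in \eqref{les} is the map from
motivic to etale cohomology $H^{2s+1-i}(k(x),\Z/m(s))$. It is bijective for
$i>s$ by the Beilinson-Lichtenbaum theorem \cite{voevodsky,gl2,gl1}. For
$i\leq s$ its source is zero, because there are no cycles in this degree.
\end{enumerate}

\begin{theorem}\label{comparison}
For every scheme $X$ we have
$$H^K_i(X,\Q/\Z)\cong\Hom(H^i_c(X^\an,\Z),\Q/\Z).$$
\end{theorem}

\proof
Fix $l$, and let $W_i$, $E_i$, $C_i$ be the Pontrjagin duals of $W^i$, $E^i$,
$C^i$. Write $K_i=H^K_i(-,\Q_l/\Z_l)$. By (D), $E_i=H^F_i(-,\Q_l/\Z_l)$, so we
have maps of homology theories
$$K_i\longleftarrow E_i\longrightarrow W_i .$$
We claim that at a point $x$ of dimension $s$, both maps are bijective for
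$i\leq s$, and both targets vanish for $i>s$.

For $K$ this follows from (N) and \eqref{les}. For $W$, the vanishing is Lemma
\ref{rational} a), and by \eqref{wec} it remains to show that $C_i(x)=0$ for
$i\leq s$. This group does not change under a finite purely inseparable
extension of $k(x)$. By de Jong's theorem we can thus assume that $x$ is the
generic point of a quotient variety. The open subsets in Proposition \ref{key}
are cofinal, and the dual of that proposition gives $C_i(x)=0$.

Since $E_i(x)=0$ for $i<s$ by Lemma \ref{rational} c), the spectral sequences
\eqref{niveau} for $K$ and $W$ are concentrated in the row $t=0$. In both cases
this row is isomorphic, as a complex, to the row $t=0$ for $E$. Hence
$K_i(X)\cong W_i(X)$, and we take the sum over $l$.
\proofend

\noindent{\it Proof of Theorem \ref{main}. }
Consider the coefficient sequence
$$0\to H^K_{i+1}(X,\Q/\Z)/m\to H^K_i(X,\Z/m)\to{}_mH^K_i(X,\Q/\Z)\to0 .$$
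Its outer terms are finite by Theorem \ref{comparison} and Lemma
\ref{rational} a). Frobenius homology is finite by (D), so $H^c_i(X,\Z/m)$ is
finite by \eqref{les}. If $X$ is smooth, proper and connected, then $X^\an$ is
compact and contractible by Lemma \ref{contract}, and the same sequence gives
b).
\proofend

\rem
The argument for $K$ in Theorem \ref{comparison} also applies with
$\Z/m$-coefficients. It shows that $H^K_*(X,\Z/m)$ is the homology of a complex
with terms $\bigoplus_{X_{(s)}}H^{s+1}_\et(k(x),\Z/m(s))$, which is Kato's
complex up to sign by \cite{jss}.

\subsection{Integral coefficients}
Conjecture $P_0$ says that $CH_0(X,i)$ is torsion for $i>0$ and all smooth
projective $X$. By alterations and the projection formula, it implies the same
for smooth proper $X$. The following consequence of Theorem \ref{main} therefore
contains \cite[Thm.~3.10]{fg}. The deduction follows \cite{integral}, where
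resolution of singularities is assumed.

\begin{corollary}\label{integral}
Let $X$ be smooth, proper and connected of dimension $d$. Then
$H^K_0(X,\Z)\cong\Z$, and $H^K_i(X,\Z)\cong CH_0(X,i)_\Q$ for $i>0$. Moreover,
the following are equivalent:
\begin{enumerate}
\item $CH_0(X,i)$ is torsion for all $i>0$.
\item The groups $H^c_i(X,\Z)$, $H^F_i(X,\Z)$, $H^K_i(X,\Z)$ and the Weil-etale
cohomology groups $H^i_W(X,\Z(d))$ are finitely generated for all $i$.
\end{enumerate}
\end{corollary}

\proof
By Theorem \ref{main} b), $H^K_i(X,\Z)$ is torsion free for all $i$ and
divisible for $i>0$. Rationally it is $CH_0(X,i)_\Q$, because invariants and
coinvariants of $\varphi$ on $\Z^c(\bar X)_\Q$ agree. Zero-cycles of degree zero
on $X$ are torsion, as one sees by reduction to curves. So $H^K_0(X,\Z)$ has
rank one, and the degree maps it isomorphically onto $\Z$. This proves the first
assertion, and b) $\Rightarrow$ a).

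Assume a). For $i\geq0$, the torsion subgroup of $CH_0(X,i)$ is a quotient of
$H^c_{i+1}(X,\Q/\Z)$. By \eqref{les}, Theorem \ref{comparison} and (D), the
latter group is dual to $\prod_lH^{i+2}(X_\et,\Z_l)$. Each factor is finite by
Lemma \ref{rational} b). Almost all factors vanish. Indeed, for projective $X$
the groups $H^j(\bar X,\Z_l)$ are torsion free for almost all $l$
\cite{gabber}, and $\det(1-\varphi)$ on them is a non-zero integer independent
of $l\neq p$ if $j>0$ \cite{deligne}. For proper $X$, pull-back to a smooth
projective alteration is injective if $l\neq p$ is prime to the degree.

Thus $H^c_i(X,\Z)$ is finitely generated, and so is $H^F_i(X,\Z)$ by
\eqref{les}. Finally, $H^F_i(X,\Z)\cong H^{2d+1-i}_W(X,\Z(d))$ by etale descent
for $\Z^c$ over $\bar k$ \cite[Thm.~3.1]{duality}.
\proofend

\begin{thebibliography}{99}
\bibitem{ber1} {\sc V.Berkovich}, Spectral theory and analytic geometry over
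non-Archimedean fields. Math. Surveys Monogr. 33, Amer. Math. Soc., 1990.

\bibitem{ber2} {\sc V.Berkovich}, \'Etale cohomology for non-Archimedean
analytic spaces. Publ. Math. IH\'ES 78 (1993), 5--161.

\bibitem{ber3} {\sc V.Berkovich}, An analog of Tate's conjecture over local and
finitely generated fields. Int. Math. Res. Not. 2000, no. 13, 665--680.

\bibitem{bloch} {\sc S.Bloch}, The moving lemma for higher Chow groups.
J. Algebraic Geom. 3 (1994), 537--568.

\bibitem{deligne} {\sc P.Deligne}, La conjecture de Weil I. Publ. Math. IH\'ES
43 (1974), 273--307.

\bibitem{gabber} {\sc O.Gabber}, Sur la torsion dans la cohomologie $l$-adique
d'une vari\'et\'e. C. R. Acad. Sci. Paris 297 (1983), 179--182.

\bibitem{duality} {\sc T.Geisser}, Duality via cycle complexes. Ann. of Math.
172 (2010), 1095--1126.

\bibitem{integral} {\sc T.Geisser}, Arithmetic homology and an integral version
of Kato's conjecture. J. Reine Angew. Math. 644 (2010), 1--22.

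\bibitem{fg} {\sc T.Geisser}, Finite generation conjectures for cohomology over
finite fields. arXiv preprint, March 2011.

\bibitem{gl1} {\sc T.Geisser, M.Levine}, The $K$-theory of fields in
characteristic $p$. Invent. Math. 139 (2000), 459--493.

\bibitem{gl2} {\sc T.Geisser, M.Levine}, The Bloch-Kato conjecture and a theorem
of Suslin-Voevodsky. J. Reine Angew. Math. 530 (2001), 55--103.

\bibitem{illusie} {\sc L.Illusie}, Complexe de de Rham-Witt et cohomologie
cristalline. Ann. Sci. \'Ecole Norm. Sup. 12 (1979), 501--661.

\bibitem{jannsen} {\sc U.Jannsen}, Hasse principles for higher-dimensional
fields. Ann. of Math. 183 (2016), 1--71.

\bibitem{js} {\sc U.Jannsen, S.Saito}, Kato conjecture and motivic cohomology
over finite fields. arXiv:0910.2815.

\bibitem{jss} {\sc U.Jannsen, S.Saito, K.Sato}, \'Etale duality for
constructible sheaves on arbitrary schemes. J. Reine Angew. Math. 688 (2014),
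1--65.

\bibitem{dj1} {\sc A.J.de Jong}, Smoothness, semi-stability and alterations.
Publ. Math. IH\'ES 83 (1996), 51--93.

\bibitem{dj2} {\sc A.J.de Jong}, Families of curves and alterations. Ann. Inst.
Fourier 47 (1997), 599--621.

\bibitem{kato} {\sc K.Kato}, A Hasse principle for two-dimensional global
fields. J. Reine Angew. Math. 366 (1986), 142--183.

\bibitem{km} {\sc N.Katz, W.Messing}, Some consequences of the Riemann
hypothesis for varieties over finite fields. Invent. Math. 23 (1974), 73--77.

\bibitem{kelly} {\sc S.Kelly, S.Saito}, Weight homology of motives.
arXiv:1411.5831.

\bibitem{ks} {\sc M.Kerz, S.Saito}, Cohomological Hasse principle and motivic
cohomology for arithmetic schemes. Publ. Math. IH\'ES 115 (2012), 123--183.

\bibitem{ks2} {\sc M.Kerz, S.Saito}, Cohomological Hasse principle and
resolution of quotient singularities. arXiv:1111.7177.

\bibitem{mv} {\sc S.Molokov, V.Vologodsky}, On the weight zero motivic
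cohomology. arXiv:2411.18274.

\bibitem{poonen} {\sc B.Poonen}, Bertini theorems over finite fields. Ann. of
Math. 160 (2004), 1099--1127.

\bibitem{serre} {\sc J.-P.Serre}, Sur la topologie des vari\'et\'es
alg\'ebriques en caract\'eristique $p$. Symposium internacional de topolog\'ia
algebraica, Mexico, 1958, 24--53.

\bibitem{suwa} {\sc N.Suwa}, A note on Gersten's conjecture for logarithmic
Hodge-Witt sheaves. $K$-Theory 9 (1995), 245--271.

\bibitem{thuillier} {\sc A.Thuillier}, G\'eom\'etrie toro\"idale et
g\'eom\'etrie analytique non archim\'edienne. Manuscripta Math. 123 (2007),
381--451.

\bibitem{voevodsky} {\sc V.Voevodsky}, On motivic cohomology with
$\Z/l$-coefficients. Ann. of Math. 174 (2011), 401--438.
\end{thebibliography}
\end{document}
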